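\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=black]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Kb}{\mathbb K}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Mb}{\mathbb M}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Vb}{\mathbb V}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\dd}{\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
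\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step} #1.}

\title[Lenard--Balescu thermalization from the full hierarchy]{Lenard--Balescu thermalization\\ from the full BBGKY hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a tagged particle in an interacting mean-field gas at equilibrium, with density $N$, in a periodic box of size $L$, coupled to a Langevin bath of friction $\sigma/N$. We prove that, as $N\uparrow\infty$ and then $L\uparrow\infty$, its velocity on the kinetic timescale $t\sim N$ is described by the linear Lenard--Balescu equation, with dynamical screening and with the bath term. The convergence is uniform in time and holds in $L^2$ for the density of the whole system. It is valid in every dimension $d\ge2$, for every positive-definite Schwartz potential, and for every $\sigma>0$. Letting $\sigma$ vanish slowly, we obtain the Lenard--Balescu equation with no bath term. Earlier derivations on this timescale either truncated the hierarchy of correlations or suppressed the interactions within the gas. The proof combines phase-mixing estimates on the projected hierarchy, a graph argument excluding echoes, and analytic continuation in the friction.
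\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textbf{MSC-class:} Primary 82C40; Secondary 35Q70, 35Q84, 60K35, 82C31.

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and let $N,L\ge1$ be integers. A tagged particle, labeled $0$, moves among $n:=NL^d$ background particles in the box $\T_L^d:=(\R/L\mathbb Z)^d$ according to
\begin{equation}\label{eq:SDE}
\left\{\begin{array}{l}
\dd X_i=V_i\,\dd t,\qquad 0\le i\le n,\\[1mm]
\dd V_i=-\frac1N\sum_{j=0}^n\nabla W_L(X_i-X_j)\,\dd t-\frac\sigma NV_i\,\dd t+\sqrt{\frac{2\sigma}N}\,\dd B_i .
\end{array}\right.
\end{equation}
The $B_i$ are independent Brownian motions, and $W_L$ is the periodization of a real even potential $W$ with
\begin{equation}\label{eq:W}
W\in\mathcal S(\R^d)\setminus\{0\},\qquad \hat W(k):=\int_{\R^d}e^{-ik\cdot x}W(x)\,\dd x\ge0 .
\end{equation}
The Gibbs measure
\[M^N\propto\exp\Big(-\frac12\sum_{i=0}^n|v_i|^2-\frac1{2N}\sum_{i,j=0}^nW_L(x_i-x_j)\Big)\]
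is invariant. Since $W$ is not assumed to be small, any other temperature reduces to this one by rescaling. We write $M$ and $M_1$ for the standard Gaussian densities on $\R^d$ and $\R$. Initially, the background is distributed according to its own $n$-particle Gibbs measure. The tagged particle is independent of it, with uniform position and velocity density $f^\circ$. We denote by $F_t^N$ the law of the system and by $f_t^N$ the law of $V_0(t)$.

\subsubsection{Lenard--Balescu thermalization}
The mean force on the tagged particle vanishes, and its fluctuations have size $N^{-1/2}$. According to the theory of Lenard and Balescu~\cite{Lenard,Balescu}, they thermalize the particle on the timescale $t=N\tau$. More precisely, $f^N_{N\tau}$ should converge, in a large box, to the solution of
\begin{equation}\label{eq:LB}
\partial_\tau f=\Div\big((\sigma\operatorname{Id}+\Dc)(\nabla f+vf)\big),\qquad f|_{\tau=0}=f^\circ .
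\end{equation}
Here, with $\hat k:=k/|k|$,
\begin{equation}\label{eq:D}
\Dc(v):=\int_{\R^d}\frac{k\otimes k}{|k|}\,\frac{\pi\hat W(k)^2M_1(\hat k\cdot v)}{|1+\hat W(k)\Phi(\hat k\cdot v)|^2}\,\frac{\dd k}{(2\pi)^d},
\qquad
\Phi(u):=\int_\R\frac{yM_1(y)}{y-u-i0}\,\dd y .
\end{equation}
The function $1+\hat W\Phi$ is the dielectric function, which encodes the collective response of the gas. We refer to~\cite{DSR,DLB} for this conjecture and its history.

\subsubsection{Previous results}
For $\sigma=0$, in a fixed box and at high temperature, Duerinckx and Saint-Raymond~\cite{DSR} identified the Lenard--Balescu operator as the first correction to mean field on the timescales $t\sim N^r$, $r<\frac1{18}$. A nonlinear counterpart on shorter timescales is given in~\cite{D21}. The velocity distribution does not yet evolve on those timescales.

Two recent works reach $t\sim N$ for modified models. Bodineau and Le Bris~\cite{BLB} need no noise, but their background particles do not interact with each other. There is then no screening, and the limit is the linear Landau equation. Duerinckx and Le Bihan~\cite{DLB} start, as we do, from a large box and a velocity diffusion of order $1/N$. They then neglect screening, replace the BBGKY hierarchy by a simplified one, and \emph{truncate} it at a fixed order $m_0$. For $m_0\ge3$, they derive the linear Landau equation, with a rate, provided that $d\ge28m_0+70$ and that the diffusion constant is large depending on $m_0$. They single out the truncation as their main restriction and leave its removal open.

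The difficulty is one of scaling. The bath needs a time $N^{1/3}$ to damp the filaments created by free transport. During that time, the fluctuating force displaces each particle by a distance of order one. The expansion in correlations thus has no small parameter as $N\uparrow\infty$.

\subsubsection{Hierarchical estimates}
Our starting point is the approach to Gibbs relaxation of Bernou and Duerinckx~\cite{BD}, designed for a friction of order one and weak interactions. They project every variable of the hierarchy away from equilibrium. The main operator at level $j$ is then a sum of $j$ coercive one-particle operators, which pays for the $j$ interaction terms. Dissipation absorbs the velocity derivative, and a bootstrap along the hierarchy closes the estimates without truncation.

We transfer this scheme to~\eqref{eq:SDE}, where the friction is too weak to provide the coercivity. We use instead a one-particle multiplier that measures phase mixing, again summed over the $j$ variables. Each leading interaction term is the product of a velocity average and a velocity derivative. Phase mixing controls the first factor and the bath controls the second.

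\subsubsection{Overview of main results}
We derive~\eqref{eq:LB} from the particle system~\eqref{eq:SDE} itself. There is no truncation, screening is kept, and $d\ge2$ and $\sigma>0$ are arbitrary. The argument has three further ingredients.
\begin{enumerate}[---]
\item \emph{Removal of the truncation:} correlations of order $j$ grow at most polynomially in $j$ in the phase-mixing norm. For large $\sigma$, truncated correctors decay at a faster polynomial rate, uniformly in $N$ and $L$.
\item \emph{Absence of echoes:} for generic wave vectors and $d\ge2$, every diagram beyond the Lenard--Balescu ones vanishes in the limit. This follows from a short argument on the cycles of the diagram.
\item \emph{Continuation in the friction:} the resolvent of the particle system is bounded and holomorphic in $\re\sigma>0$. Convergence for large $\sigma$ therefore implies convergence for all $\sigma>0$.
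\end{enumerate}
Several tools are borrowed. Orthogonal expansions near equilibrium are used in~\cite{BGSR,DSR}, and their Fock space form is close to~\cite{LNSS}. Our correctors solve a screened version of the truncated hierarchy of~\cite{DLB}. Truncated resolvent equations with polynomial weights in the level go back to~\cite{LY}; see also~\cite{KLO}, and~\cite{CGT} for a critical problem. The multiplier is a positive commutator in the sense of~\cite{Kato68}, combined with van Kampen's diagonalization~\cite{vK}. Analyticity in the molecular diffusivity is familiar in homogenization~\cite{AM}.

\subsection{Main results}
Our main theorem describes the law of the entire system at all times.

\begin{theor}[Lenard--Balescu thermalization]\label{th:main}
Let $d\ge2$, let $W$ satisfy~\eqref{eq:W}, and let $f^\circ\in L^2(M^{-1})$ be a probability density. Let $f$ solve~\eqref{eq:LB}. For every compact set $\Sigma\subset(0,\infty)$,
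\begin{equation}\label{eq:main}
\lim_{L\uparrow\infty}\ \limsup_{N\uparrow\infty}\ \sup_{\sigma\in\Sigma}\ \sup_{\tau\ge0}\Big\|\frac{F^N_{N\tau}}{M^N}-\frac{f_\tau}{M}(v_0)\Big\|_{L^2(M^N)}=0 .
\end{equation}
In particular, the same holds for $\|f^N_{N\tau}-f_\tau\|_{L^2(M^{-1})}$.
\end{theor}

Convergence in this norm also shows that the tagged velocity becomes Markovian.

\begin{cor}[Limit process]\label{cor:fdd}
For every $\sigma>0$, in the same limit, the finite-dimensional distributions of $(V_0(N\tau))_{\tau\ge0}$ converge to those of the diffusion process with forward equation~\eqref{eq:LB}.
\end{cor}

\subsection{Extension: vanishing friction}
As $\sigma$ is arbitrary, the bath can be made negligible on the kinetic timescale. The thermalization is then due to the interactions alone. For $\sigma=0$, equation~\eqref{eq:LB} is understood through the closure in $L^2(M)$ of the form $\int\nabla h\cdot\Dc\nabla h\,M$ on $C_c^\infty(\R^d)$.

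\begin{theor}[Friction $o(1/N)$]\label{th:zero}
There are functions $L_*(N)\to\infty$ and $\sigma_*(L)\to0$, depending only on $d,W$, with the following property. If $L=L_N\to\infty$ and $\sigma=\sigma_N\to0$ satisfy $L_N\le L_*(N)$ and $\sigma_N\ge\sigma_*(L_N)$, then for every $f^\circ$ as above,
\[\lim_{N\uparrow\infty}\ \sup_{\tau\ge0}\Big\|\frac{F^N_{N\tau}}{M^N}-\frac{f_\tau}{M}(v_0)\Big\|_{L^2(M^N)}=0,\qquad\text{where}\quad\partial_\tau f=\Div\big(\Dc(\nabla f+vf)\big),\quad f|_{\tau=0}=f^\circ.\]
\end{theor}

\begin{rem}
The proof gives no rate, and $L_*,\sigma_*$ are not explicit. We do not treat Newton's equations with $\sigma=0$ at finite $N$, the opposite order of the limits in $N$ and $L$, or the nonlinear equation. The large box and the condition $d\ge2$ are needed only to exploit Lemma~\ref{lem:hist}(ii).
\end{rem}

\subsection{Examples}
Assumption~\eqref{eq:W} covers the Gaussian core model $W(x)=\beta e^{-|x|^2}$ and the mollified Yukawa interaction $\hat W(k)=\beta e^{-a|k|^2}/(b+|k|^2)$, for all $\beta,a,b>0$. For large $\beta$, screening is not a small correction to the Landau tensor.

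\subsection*{Notation}
\begin{enumerate}[---]
\item Constants $C,c$ and the symbol $\lesssim$ may depend on $d,W$, on the test function $h$ once it is fixed, and on the parameters shown as subscripts. They never depend on $N$, and depend on $L$ only when this is indicated.
\item We set $\la v\ra:=(1+|v|^2)^{1/2}$, $\gamma:=M^{1/2}$, $z=(x,v)$, and $S:=\triangle_v-v\cdot\nabla_v$.
\item The index $l$ runs over $\frac{2\pi}L\mathbb Z^d\setminus\{0\}$, and
\[w_l:=\hat W(l),\qquad K_l:=-ilw_l,\qquad\kappa_l:=(1+w_l)^{1/2},\qquad\varrho:=N^{1/2}L^{-d/2}.\]
\end{enumerate}

\subsection*{Plan of the paper}
In Section~\ref{sec:prelim} we write the exact hierarchy and estimate its solution. In Section~\ref{sec:corr} we construct correctors and compute their limits. The main results are deduced in Section~\ref{sec:proof}.

\section{Preliminary}\label{sec:prelim}

\subsection{Resolvents and analytic continuation}
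In the time variable $\tau$, the generators of~\eqref{eq:SDE} and~\eqref{eq:LB} are
\[\Gc_N:=\sum_{i=0}^n(\sigma S_i+Nv_i\cdot\nabla_{x_i})-\sum_{i,j=0}^n\nabla W_L(x_i-x_j)\cdot\nabla_{v_i},\qquad \Gc:=(\nabla-v)\cdot(\sigma+\Dc)\nabla,\]
acting on $L^2(M^N)$ and $L^2(M)$. The tensor $\Dc$ is bounded, continuous, even and positive definite; its denominator is bounded below by Step~1 of the proof of Lemma~\ref{lem:mix}.

\begin{lem}\label{lem:res}
The resolvents $R_N:=(1-\Gc_N)^{-1}$ and $R:=(1-\Gc)^{-1}$ extend holomorphically to $\re\sigma>0$, with norm at most one. Moreover, $\psi=R_N^*\varphi$ satisfies $\|\psi\|^2+\re\sigma\|\nabla_v\psi\|^2\le\|\varphi\|^2$ in $L^2(M^N)$.
\end{lem}

\begin{proof}
For $R$, apply the Lax--Milgram lemma in $H^1(M)$. For $R_N$, let $H^1$ be the space of $\psi$ with $\psi,\nabla_v\psi\in L^2(M^N)$, and let $Y$ be the space of $\psi\in H^1$ with $\sum_iv_i\cdot\nabla_{x_i}\psi\in H^{-1}$. For fixed $N,L$, these spaces do not depend on $W$. If $W=0$, then $1-\Gc_N:Y\to H^{-1}$ is invertible, by Lax--Milgram on each spatial Fourier mode. In general, mollification in $x$ justifies $\re\la\psi,\Gc_N\psi\ra=-\re\sigma\|\nabla_v\psi\|^2$ on $Y$. The continuity method along $sW$, $0\le s\le1$, then gives invertibility and the bounds. The same applies to the adjoint. Holomorphy follows as $\Gc_N$ is affine in $\sigma$.
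\end{proof}

We use Vitali's theorem in the following form, which follows from Montel's theorem by contradiction, after composing with linear functionals.

\begin{lem}\label{lem:vitali}
Let $U\subset\mathbb C$ be open and connected, let $U_0\subset U$ be compact, let $E\subset U$ be a nontrivial segment, and let $\alpha_0\in U$ and $\delta>0$. There are $\delta'>0$, a finite set $E'\subset E$ and an integer $r$ with the following property. A Banach-valued holomorphic function on $U$, bounded by one, is bounded by $\delta$ on $U_0$ as soon as either its values on $E'$ or its first $r$ Taylor coefficients at $\alpha_0$ are bounded by $\delta'$.
\end{lem}

\subsection{Spaces of correlations}
Let $\mathfrak h:=L^2(\T_L^d\times\R^d;L^{-d}\dd z)$. An observable $h$ is represented by $\gamma h\in\mathfrak h$. Let $\Fc_j$ be the space of $g(z_0,\dots,z_j)\in\mathfrak h^{\otimes(j+1)}$ that are symmetric in $z_1,\dots,z_j$, with norm $\|\cdot\|$. On $\Fc_j$, for a one-particle operator $T$, we set $\dG(T):=\sum_{i=1}^jT_i$ and $\Gamma(T):=\prod_{i=1}^jT_i$, as well as
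\[\Nc:=j,\qquad\Lambda:=\sum_{i=0}^j(1-\triangle_{v_i}),\qquad\mathbb S:=\sum_{i=0}^j\big(\triangle_{v_i}-\tfrac14|v_i|^2+\tfrac d2\big),\qquad D_l:=\sum_{i=0}^je^{il\cdot x_i}K_l\cdot\nabla_{v_i}.\]
Note that $\mathbb S$ represents $\sum_iS_i$. Annihilation operators are defined by
\[a_l(q)g:=\sqrt j\int e^{-il\cdot x_j}q(v_j)\,g\,L^{-d}\dd z_j,\qquad a_l:=a_l(\gamma),\qquad b_l:=a_{-l}(\gamma K_l\cdot v),\]
and $a_l^\dagger$ is the adjoint of $a_l$. Writing $(k_i,\eta_i)$ for the Fourier variables dual to $(x_i,v_i)$, and $\omega(k):=\min(1,|k|)$, we define
\[\|g\|_s:=\|\Lambda^{s/2}g\|,\qquad\|g\|_+^2:=\|g\|_1^2+\sum_{i=0}^j\|v_ig\|^2,\qquad [g]^2:=N\sum_{i=1}^j\big\|\omega(k_i)^{1/2}\la\eta_i\ra^{-1}\hat g\big\|^2 .\]
The \emph{phase-mixing seminorm} $[\cdot]$ controls velocity averages:
\begin{equation}\label{eq:ann}
N\sum_l\omega(l)\|a_l(q_l)g\|^2\lesssim\sup_l\|q_l\|_{H^1}^2\,[g]^2 .
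\end{equation}
The function $\vartheta(k):=|k|\hat W(k)\omega(k)^{-1/2}$ is continuous and rapidly decaying, so that $L^{-d}\sum_l(\vartheta+\vartheta^2)(l)\lesssim1$. The leading interaction terms will be
\[\Ab:=\varrho\sum_l\kappa_l^{-1}a_{-l}^\dagger D_l,\qquad-\Ab^*=\varrho\sum_l\kappa_l^{-1}D_la_l .\]
Since $\|D_lg\|\le|K_l|(j+1)^{1/2}\|g\|_1$, estimate~\eqref{eq:ann} yields
\begin{equation}\label{eq:A}
|\la g',\Ab g\ra|\lesssim(j+1)^{1/2}[g']\,\|g\|_1,\qquad g\in\Fc_j,\quad g'\in\Fc_{j+1}.
\end{equation}

\subsection{Phase mixing}
Let $\pi_v$ be the orthogonal projection onto $\gamma$ in $L^2(\R^d)$. For $\alpha\in[0,1]$, let $Z_\alpha$ act as $1+\alpha(\kappa_k-1)\pi_v$ on the spatial mode $k\ne0$, and as the identity on the mode $0$. Set
\[\ell_\alpha:=Z_\alpha(v\cdot\nabla_x)Z_\alpha,\qquad\Vb_\alpha:=v_0\cdot\nabla_{x_0}+\dG(\ell_\alpha).\]
These operators are skew-adjoint, and $\ell_1$ is the symmetrized linearized Vlasov operator. On the mode $k\ne0$,
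\begin{equation}\label{eq:ell}
\ell_\alpha=ik\cdot v+i\alpha(\kappa_k-1)\big(\pi_v(k\cdot v)+(k\cdot v)\pi_v\big).
\end{equation}
We drop the index $\alpha$ when $\alpha=1$.

\begin{lem}\label{lem:mix}
For $\alpha\in[0,1]$, there is a self-adjoint operator $B$ on $\mathfrak h$, diagonal in $k$, and bounded on $H^s_v$ for $|s|\le1$ and on $\la v\ra^{-1}L^2$ uniformly in $k,\alpha,L$, such that $\Bb:=\dG(B)$ satisfies
\begin{equation}\label{eq:mourre}
[g]^2\lesssim-N\re\la\Bb g,\Vb_\alpha g\ra\qquad\text{whenever $\|g\|_1+\|\Vb_\alpha g\|_{-1}<\infty$.}
\end{equation}
On $\Fc_j$, the operator $\Bb$ is bounded by $Cj$ for each of $\|\cdot\|_1$, $\|\cdot\|_+$ and $[\cdot]$. The symmetry of $g$ is not needed.
\end{lem}

\begin{proof}
Set $B=0$ on the mode $0$. Fix $k\ne0$, let $u:=\hat k\cdot v$, and write $Z_\alpha^2=1+\mu\pi_v$, where $0\le\mu\le\|\hat W\|_\infty$.

\step1 Diagonalization.\\
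For $\zeta\notin\R$, define
\[\Phi_g(\zeta):=\int_{\R^d}\frac{u\gamma g}{u-\zeta}\,\dd v,\qquad\varepsilon(\zeta):=1+\mu\Phi_\gamma(\zeta)=1+\mu\int_\R\frac{y^2M_1(y)}{y^2-\zeta^2}\,\dd y,\]
and denote the boundary values on $\R$ by $\Phi_g^\pm,\varepsilon^\pm$. For $\mu>0$, the number $\varepsilon(\zeta)$ is real only for imaginary $\zeta$, where it is at least $1$. Also, $\operatorname{Im}\varepsilon^\pm(u)=\pm\pi\mu uM_1(u)$, $\varepsilon^\pm(0)=1+\mu$, and $\varepsilon\to1$ at infinity. By compactness in $\mu$, we get $|\varepsilon|\ge c$, and $1/\varepsilon^\pm$ has bounded derivatives of all orders. Let
\[Jg:=g-\mu\gamma\,\Phi_g^+(u)/\varepsilon^+(u).\]
The identity $\Phi_{ug}(\zeta)=\zeta\Phi_g(\zeta)+\la\gamma,ug\ra$ gives $J(1+\mu\pi_v)u=uJ$, that is,
\[JZ_\alpha\ell_\alpha=i|k|u\,JZ_\alpha.\]
For $g$ in the Schwartz class, Plemelj's formula shows that $\Phi_g/\varepsilon$ and $\Phi_{Jg/\varepsilon^-}$ have the same jump across $\R$. Both vanish at infinity, so they coincide. Hence $J$ has a left inverse:
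\[g=Jg+\mu\gamma\,\Phi^+_{Jg/\varepsilon^-}(u).\]
The map $g\mapsto\gamma\Phi_g^+(u)$ consists of a multiplication by $u\gamma$, an integration transverse to $k$, a Riesz projection, and a multiplication by $\gamma$. Therefore $J$, its adjoint and its left inverse are bounded on all the spaces in the statement. So are $Z_\alpha^{\pm1}$.

\step2 Conclusion.\\
Let $B:=-(JZ_\alpha)^*\arctan(\hat k\cdot\eta)\,JZ_\alpha$. As $iu$ acts as $-\hat k\cdot\nabla_\eta$ in Fourier variables,
\[-\re\la Bg,\ell_\alpha g\ra=\tfrac12|k|\,\big\|\la\hat k\cdot\eta\ra^{-1}\widehat{JZ_\alpha g}\big\|^2\gtrsim|k|\,\|g\|_{H^{-1}}^2 .\]
Now $B_i$ commutes with the skew-adjoint terms of $\Vb_\alpha$ that act on other variables. Summing over $i$ thus gives~\eqref{eq:mourre} for smooth decaying $g$. The general case follows by cutting off in $k$ and $v$, which commutes with free transport, and then mollifying. The bounds on $\Bb$ follow from the triangle inequality.
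\end{proof}

\subsection{BBGKY hierarchy for correlations}
Let $M^\otimes:=(L^{-d}M\,\dd z)^{\otimes(n+1)}$, and let $\pi^\bot$ be the projection onto $\gamma^\bot$ in $\mathfrak h$. To $g\in\Fc_j$ we associate the observable
\[Ig:=(j!\,n^j)^{-1/2}\sum_{\substack{1\le i_1,\dots,i_j\le n\\ \text{distinct}}}\frac{\Gamma(\pi^\bot)g}{\gamma^{\otimes(j+1)}}(z_0,z_{i_1},\dots,z_{i_j}).\]
Different levels have orthogonal images in $L^2(M^\otimes)$, and
\begin{equation}\label{eq:I}
\|Ig\|_{L^2(M^\otimes)}^2=\prod_{i=0}^{j-1}\big(1-\tfrac in\big)\,\|\Gamma(\pi^\bot)g\|^2 .
\end{equation}
Set $\Theta:=1-\Nc/n$ and $d_l:=e^{il\cdot x}K_l\cdot(\nabla_v+\frac v2)$. Then
\begin{align}
\Big(\sum_{i=0}^ne^{-il\cdot x_i}\Big)I&=I\big(\sqrt n\,(a^\dagger_{-l}+\Theta a_l)+E_l^0\big),&E_l^0&:=e^{-il\cdot x_0}+\dG(e^{-il\cdot x}\pi^\bot),\label{eq:X}\\
\Big(\sum_{i=0}^ne^{il\cdot x_i}K_l\cdot\nabla_{v_i}\Big)I&=I\big(\sqrt n\,\Theta b_l+D_l^0\big),&D_l^0&:=(d_l)_0+\dG(d_l).\label{eq:Y}
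\end{align}
Indeed, an index $i\notin\{0,i_1,\dots,i_j\}$ gives the creation term. For $i\in\{i_1,\dots,i_j\}$, split the result into its $\pi^\bot$ part and its average in $z_i$. The average is repeated $n-j+1$ times, which gives the factor $\Theta$.

To account for the correlations of the Gibbs measure, we set, on vectors with finitely many levels,
\[\Jc:=I\Ub,\qquad\Ub:=e^{Q}\,\Gamma(Z),\qquad Q:=\tfrac12\sum_lc_la_la_{-l},\qquad c_l:=\frac{w_l}{1+w_l}.\]

\begin{lem}\label{lem:lift}
For fixed $L$ and $N$ large enough, we have $M^N\le C_LM^\otimes$, and $\|\Jc g\|_{L^2(M^N)}\le2\|g\|$ for all $g\in\Fc_j$ with $j\le c_L\log N$.
\end{lem}

\begin{proof}
As $\Ub$ commutes with $\Gamma(\pi^\bot)$, we may work in the range of the latter. Let $\phi$ be the smooth centered real Gaussian field with covariance $\sum_lw_le^{il\cdot(x-y)}$, and let $\xi:=n^{-1/2}\sum_{i=0}^n\phi(x_i)$. The density $M^N/M^\otimes$ is proportional to $\mathbb E_\phi e^{i\xi}\in(0,1]$. Let $\Xi:=\sum_l\hat\phi_l(a_l^\dagger+a_{-l})$, where $\phi=\sum_l\hat\phi_le^{il\cdot x}$. By~\eqref{eq:I}, \eqref{eq:X} and the canonical commutation relations, for $0\le s\le1$,
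\[\|(\xi I-I\Xi)u\|\lesssim n^{-1/2}\|\phi\|_\infty\|(\Nc+1)u\|,\qquad\|(\Nc+1)e^{is\Xi}u\|\lesssim(1+\|\phi\|_\infty^2)\|(\Nc+1)u\| .\]
Duhamel's formula for $e^{i\xi}I-Ie^{i\Xi}$ and~\eqref{eq:I} then give, for $u$ with levels at most $j$,
\begin{equation}\label{eq:gauss}
\int|Iu|^2\,\mathbb E_\phi e^{i\xi}\,\dd M^\otimes=\la u,\mathbb E_\phi e^{i\Xi}u\ra+O_L\big(N^{-1/2}(j+1)^2\|u\|^2\big).
\end{equation}
We use the Wiener chaos isomorphism~\cite{Janson}, with $z_0$ as a parameter. It sends the exponential vector of a real $f\in\gamma^\bot$ to $\exp(\mathsf w(f)-\frac12\|f\|^2)$, where $\mathsf w$ is a white noise. The operator $\mathbb E_\phi e^{i\Xi}$ becomes the weight $\exp(-\frac12\sum_lw_l|\mathsf w(e^{il\cdot x}\gamma)|^2)$, of mass $\mathsf z:=\prod_l\kappa_l^{-1}>0$. Under this weight, once normalized, $f\mapsto\mathsf w(Zf)$ is a white noise. Since $1-c_l=\kappa_l^{-2}$, the image under $\Ub$ of the exponential vector of $f$ is $\exp(\mathsf w(Zf)-\frac12\|f\|^2)$. Consequently,
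\[\la\Ub g,\mathbb E_\phi e^{i\Xi}\,\Ub g\ra=\mathsf z\|g\|^2 .\]
Taking $u=\gamma\in\Fc_0$ in~\eqref{eq:gauss} shows that the normalization of $M^N$ tends to $\mathsf z$, whence the first claim. Next, $\|Q\|\le C_Lj$ on levels at most $j$, so $\|\Ub g\|\le e^{C_Lj}\|g\|$. The second claim follows from~\eqref{eq:gauss} with $u=\Ub g$.
\end{proof}

Call an operator \emph{tame} if it maps $\Fc_j$ into $\bigoplus_{j-p\le i\le j}\Fc_i$, and if these maps and their adjoints are bounded by $C_L(j+1)^p$ for each of $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_+$. Here $p$ is a numerical constant, and $C_L$ does not depend on $N$ or $l$.

\begin{lem}[Exact hierarchy]\label{lem:hier}
We have $\Gc_N\Jc=\Jc\Lb$, where
\begin{equation}\label{eq:L}
\Lb=\sigma\mathbb S+N\Vb+\varrho\sum_l\Big(\kappa_l^{-1}\big(a_{-l}^\dagger\tilde D_l+\tilde D_la_l\big)+E_lb_l\Big)+\Kb,
\end{equation}
\[\tilde D_l=D_l+\tfrac12\sum_{i=0}^je^{il\cdot x_i}K_l\cdot v_i+|K_l|D_l',\qquad\Kb=\Kb'+\sum_l\Kb'_l\tilde D_l,\]
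and where $D_l',E_l,\Kb',\Kb_l'$ are tame. On $\Fc_0$, we have $D'_l=0$, $E_l=e^{-il\cdot x_0}$ and $\Kb=0$.
\end{lem}

\begin{proof}
The interaction part of $\Gc_N$ is $L^{-d}$ times the sum over $l$ of the product of the two operators in parentheses on the left of~\eqref{eq:X} and~\eqref{eq:Y}. Thus $\Gc_NI=I\Lb^0$, with
\[\Lb^0=\sigma\mathbb S+N\Big(\Vb_0+\sum_l(a_{-l}^\dagger+a_l)b_l\Big)+\varrho\sum_l\Big((a^\dagger_{-l}+a_l)D_l^0+E_l^0b_l\Big)+\Kb^0 .\]
The remainder $\Kb^0$ collects $L^{-d}\sum_lE_l^0D_l^0$ and the terms containing $\Theta-1$. Their coefficients are bounded in $N$. It vanishes on $\Fc_0$ because $\sum_lK_l=0$.

We now compute $\Lb=\Ub^{-1}\Lb^0\Ub$. The operator $\mathbb S$ commutes with $\Ub$. We have $[a^\dagger_{-l},Q]=-c_la_l$ and $[\Vb_0,Q]=-\sum_l\kappa_l^{-2}a_lb_l$, and both commute with $Q$. Conjugation by $e^Q$ therefore turns the coefficient of $N$ into
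\[\Vb_0+\sum_la_{-l}^\dagger b_l=v_0\cdot\nabla_{x_0}+\dG(Z^2v\cdot\nabla_x),\]
and conjugation by $\Gamma(Z)$ turns this into $\Vb$. Similarly, $a_{-l}^\dagger+a_l$ becomes $\kappa_l^{-1}(a_{-l}^\dagger+a_l)$, $a_l$ becomes $\kappa_la_l$, and $b_l$ is unchanged.

Let $\tilde D_l,E_l,\Kb$ be the conjugates of $D_l^0,E_l^0,\Kb^0$. The commutator $[a_l,D_l^0]$ is the contraction with $\gamma K_l\cdot v$, which is odd in $l$. Hence $\sum_l\kappa_l^{-1}[a_l,\tilde D_l]=0$, and~\eqref{eq:L} follows. Finally, the conjugate of $\dG(T)$ is $\dG(Z^{-1}TZ)$ plus a series of double annihilations with summable coefficients $c_l$. For the operators $T$ at hand, all the profiles are Schwartz functions, and $Z^{\pm1}-1$ has a Schwartz kernel in $v$. This gives the stated structure.
\end{proof}

\subsection{Correlation estimates}
Let $\sigma>0$. Given any $\varphi$ with $\|\varphi\|_{L^2(M^N)}\le1$, set $\psi:=R_N^*\varphi$. Define its \emph{correlation functions} $\psi_j\in\Fc_j$ by $\la\psi_j,g\ra=\la\psi,\Jc g\ra_{L^2(M^N)}$, and write $\Psi:=(\psi_j)_{j\ge0}$. By Lemma~\ref{lem:hier},
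\begin{equation}\label{eq:weak}
\la\Psi,(1-\Lb)u\ra=\la\varphi,\Jc u\ra_{L^2(M^N)}
\end{equation}
for all $u$ with finitely many levels and $\|u\|_++\|\Vb u\|_{-1}<\infty$.

\begin{prop}\label{prop:apriori}
There is a numerical constant $p_0$ such that, for all $L\ge1$, $\sigma>0$ and $j\ge0$,
\[\limsup_{N\uparrow\infty}\ \sup_{\varphi}\big(\|\psi_j\|_++[\psi_j]\big)\le C_{L,\sigma}(j+1)^{p_0}.\]
\end{prop}

\begin{proof}
Let $j_N:=\lfloor c_L\log N\rfloor$. The map $\Jc$ intertwines the self-adjoint operators $\mathbb S$ and $\sum_iS_i$. Lemmas~\ref{lem:res} and~\ref{lem:lift} thus give $\|(1-\mathbb S)^{1/2}\psi_j\|\lesssim_\sigma1$ for $j\le j_N$. In particular,
\begin{equation}\label{eq:crude}
\|\psi_j\|_+\lesssim_\sigma(j+1)^{1/2},\qquad[\psi_j]\lesssim_\sigma(Nj)^{1/2}.
\end{equation}
We improve the second bound by a bootstrap. Set $x_j:=1+\max_{i\le j}[\psi_i]$. For $j<j_N$, use $u=\Bb\chi\psi_j$ in~\eqref{eq:weak}, where $\chi$ is a symmetric projection onto finitely many spatial modes. By~\eqref{eq:mourre}, we have $N\re\la\psi_j,\Vb u\ra\gtrsim[\chi\psi_j]^2$.

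We bound the other terms of~\eqref{eq:weak}, up to factors $C_{L,\sigma}$ and fixed powers of $j+1$. Those without $\varrho$ are bounded by $1$, in view of~\eqref{eq:crude}. By~\eqref{eq:ann}, the creation term $\varrho\sum_l\kappa_l^{-1}\la a_{-l}\Psi,\tilde D_lu\ra$ is bounded by $x_{j+1}$. In the two annihilation terms we move $\tilde D_l$ and $E_l$ onto $\Psi$, and get the bound $[u]\lesssim jx_j$. Removing $\chi$, we obtain, for a numerical $p_0\ge1$,
\[x_j^2\le C_{L,\sigma}(j+1)^{p_0}x_{j+1},\qquad j<j_N .\]
Iteration yields
\[x_j\le x_{j_N}^{2^{j-j_N}}\prod_{r\ge0}\big(C_{L,\sigma}(j+r+1)^{p_0}\big)^{2^{-r-1}}\lesssim_{L,\sigma}(j+1)^{p_0}\,x_{j_N}^{2^{j-j_N}} .\]
For fixed $j$, the last factor tends to $1$ as $N\uparrow\infty$, by~\eqref{eq:crude}.
\end{proof}

\section{Correctors}\label{sec:corr}
We shall test~\eqref{eq:weak} with solutions of a simpler, truncated system. Let $\Pi_m$ be the projection onto $\Fc_1\oplus\dots\oplus\Fc_m$, and set
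\[\Mb_\alpha:=-\sigma\Lambda+N\Vb_\alpha+\alpha(\Ab-\Ab^*).\]
Let $\Xc$ be the space of $g=(g_1,\dots,g_m)$ with norm $(\sum_j\|g_j\|_1^2+[g_j]^2)^{1/2}$, and let $\|\cdot\|_*$ be the dual norm.

\subsection{Estimates uniform in the truncation}

\begin{prop}\label{prop:model}
For every $P\ge1$ there is $\sigma_P\ge1$, depending only on $d,W,P$, such that for $\sigma\ge\sigma_P$, $\alpha\in[0,1]$ and $s\in\Xc^*$, the equation $-\Pi_m\Mb_\alpha g=s$ has a unique solution $g\in\Xc$. Uniformly in $N,L,m,\alpha$,
\[\sum_{j=1}^m\big(j^P\|g_j\|_1^2+j^{P-1}[g_j]^2\big)\lesssim_P\sum_{j=1}^mj^{P+1}\|s_j\|_*^2 .\]
For $\alpha=0$, this also holds for functions without symmetry.
\end{prop}

\begin{proof}
For $\alpha=0$ the solution is given by~\eqref{eq:R0} below. By the continuity method, it suffices to prove the estimate. Let
\[X^2:=\sum_jj^P\|g_j\|_1^2,\qquad Y^2:=\sum_jj^{P-1}[g_j]^2,\qquad H^2:=\sum_jj^{P+1}\|s_j\|_*^2.\]
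First test the equation with $\Nc^Pg$. By antisymmetry, the interactions contribute only through
\[\alpha\re\sum_{j<m}\big((j+1)^P-j^P\big)\la g_{j+1},\Ab g_j\ra.\]
Hence, by~\eqref{eq:A},
\begin{equation}\label{eq:en}
\sigma X^2\lesssim_PH(X+Y)+XY .
\end{equation}
Next, test with $\Nc^{P-1}\Bb g$. By Lemma~\ref{lem:mix}, the transport term controls $Y^2$, the diffusion term is $O(\sigma X^2)$, and the source term is $O(H(X+Y))$. The interactions now contribute $\alpha$ times the real part of
\[\sum_{j<m}\Big((j+1)^{P-1}\la g_{j+1},[\Bb,\Ab]g_j\ra+\big((j+1)^{P-1}-j^{P-1}\big)\la g_{j+1},\Ab\Bb g_j\ra\Big).\]
The commutator $[\Bb,\Ab]$ is the sum of two operators of the same form as $\Ab$. In the first, the created profile $e^{-il\cdot x}\gamma$ is replaced by its image under $B$. In the second, $D_l$ is replaced by $\dG([B,e^{il\cdot x}K_l\cdot\nabla_v])$. As $B$ is bounded on $L^2$ and $H^1_v$, both satisfy~\eqref{eq:A}. Moreover, $\|\Bb g_j\|_1\lesssim j\|g_j\|_1$. Each summand is thus $O_P(j^{P-1/2}[g_{j+1}]\|g_j\|_1)$, and
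\[Y^2\lesssim_P\sigma X^2+H(X+Y)+XY .\]
Together with~\eqref{eq:en}, this gives $\sigma X^2+Y^2\lesssim_PH(X+Y)+XY$. The product $XY$ is absorbed for large $\sigma$.
\end{proof}

For the rest of this section, fix $\sigma\ge\bar\sigma:=\max(\sigma_1,\sigma_{2p_0+4})$ and $h\in C_c^\infty(\R^d)$. The \emph{corrector} $g^m(\alpha)$ is the solution with source
\[s:=\varrho\sum_l\kappa_l^{-1}a_{-l}^\dagger\big(e^{il\cdot x_0}K_l\cdot\gamma\nabla h\big)\in\Fc_1,\]
which satisfies $\|s\|_*\lesss1$ by~\eqref{eq:ann}. We set $g^m:=g^m(1)$. The feedback on the tagged particle is described by $\Oc=(\Oc',\Oc'')$, where
\[\Oc'g:=\varrho\sum_l\kappa_l^{-1}e^{il\cdot x_0}K_l\,a_lg_1,\qquad\Oc''g:=\varrho\sum_le^{-il\cdot x_0}b_lg_1,\qquad\text{so that}\quad\|\Oc g\|\lesssim[g_1].\]
For $m'>m$, the difference $g^{m'}-g^m$ solves the problem of order $m'$ with source $\Ab g_m^m$. Proposition~\ref{prop:model}, first with $P=2p_0+4$ and then with $P=1$, gives
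\begin{equation}\label{eq:top}
\|\Ab g^m_m\|_*\lesssim m^{-p_0-3/2},\qquad\sup_{m'\ge m}\|\Oc g^{m'}-\Oc g^m\|\lesssim m^{-1/2}.
\end{equation}

\subsection{Expansion in histories}
The operator $\Mb_\alpha$ is affine in $\alpha$. By~\eqref{eq:A} and~\eqref{eq:ell}, the map $\Pi_m(\Mb_1-\Mb_0):\Xc\to\Xc^*$ has norm at most $C_m$. Combined with Proposition~\ref{prop:model}, a Neumann series around each real $\alpha$ shows that
\begin{equation}\label{eq:holo}
\text{$\alpha\mapsto g^m(\alpha)\in\Xc$ is holomorphic and bounded near $[0,1]$, uniformly in $N$ and $L$.}
\end{equation}
The neighborhood and the bound may depend on $m$. The Taylor coefficients at $0$ are $(R_0\Pi_m(\Mb_1-\Mb_0))^iR_0s$, where $R_0:=(-\Mb_0)^{-1}$ is given on $\Fc_j$ by
\begin{equation}\label{eq:R0}
R_0=\frac1N\int_0^\infty U_t\,\dd t,\qquad\widehat{U_tg}(k,\eta+tk)=\exp\Big(-\frac\sigma N\int_0^t\big(j+1+|\eta+t'k|^2\big)\dd t'\Big)\hat g(k,\eta).
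\end{equation}

Apply to such a coefficient either $\Oc$, or $N^{1/2}a_l(q)$ at a level $j\ge2$, where $l$ is fixed and $q$ is a Schwartz function. Expand all sums and symmetrizations. Each term corresponds to a \emph{history}, that is, a sequence of events of three types.
\begin{enumerate}[---]
\item \emph{Creation:} a background particle appears with a wave vector $-l\ne0$, and $l$ is added to the wave vector of a partner.
\item \emph{Annihilation:} a background particle with nonzero wave vector is removed, and this wave vector is added to that of a partner.
\item \emph{Screening,} from~\eqref{eq:ell}: the velocity of a background particle with nonzero wave vector is integrated out, and the particle receives a new velocity profile.
\end{enumerate}
All profiles are Schwartz functions. The first event is the creation in $s$. The last one is the final contraction, counted as an annihilation with the tagged particle as partner. Between two consecutive events lies an \emph{interval}, during which $R_0$ acts and at least one background particle is present. The wave vectors always sum to zero.

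We call a history \emph{closed} if it ends with $\Oc$, and \emph{open} otherwise. Let $p,p',p''$ be the numbers of creations, annihilations and screenings. Then $p'=p$ for closed histories and $p'<p$ for open ones. A history is determined by its combinatorial type and by the created wave vectors $\mathbf l=(l_1,\dots,l_p)$. Each Taylor coefficient involves finitely many types.

As maps $\Xc\to\Xc^*$, a creation or annihilation with wave vector $l$ has norm $O_m(L^{-d/2}\vartheta(l))$, and a screening has norm $O_m(1)$. By Proposition~\ref{prop:model} for $\alpha=0$, the contribution $\mathcal H_N(\mathbf l)$ of a history of given type satisfies
\begin{equation}\label{eq:dom}
\|\mathcal H_N(\mathbf l)\|\le C\prod_{i=1}^pL^{-d}\vartheta(l_i).
\end{equation}
Here $C$ depends on the type. It is independent of $N,\mathbf l$, and also of $L$ for closed histories.

\begin{lem}[Absence of echoes]\label{lem:hist}
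Fix a type.
\begin{enumerate}[(i)]
\item If it is open, then $\|\mathcal H_N(\mathbf l)\|_{-1}\to0$ as $N\uparrow\infty$, for all $L$ and $\mathbf l$.
\item If it is closed and $p\ge2$, there is a nonzero polynomial on $(\R^d)^p$, independent of $L$, such that $\|\mathcal H_N(\mathbf l)\|\to0$ as $N\uparrow\infty$ for all $\mathbf l$ outside its zero set.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, constants may depend on $L,\mathbf l,\sigma$ and the type.

\step1 Power counting.\\
Call an interval \emph{slow} if all wave vectors vanish during it, and \emph{fast} otherwise. Let $n_s$ and $n_f$ be their numbers, so that $n_s+n_f=p+p'+p''-1$. Cut the life of each background particle at its screening events. This produces $p+p''$ \emph{strands}. Let $t\in\R_+^{n_f}$ list the durations of the fast intervals. Along a strand $a$, the variable $\eta$ of the particle changes by
\[(\mathsf Qt)_a:=\sum_{i}t_ik_{a,i},\]
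where $k_{a,i}$ is the wave vector of $a$ in the fast interval $i$, and $k_{a,i}=0$ if $a$ is absent. Define the cone $\mathcal C:=\R_+^{n_f}\cap\ker\mathsf Q$.

Each creation or annihilation carries a factor $N^{1/2}$, each screening a factor $N$, and each interval a factor $N^{-1}$. The total is $N^{1-(p+p')/2}$. Each creation or annihilation, except the first and last events, also carries a factor $O(|\eta|)$.

A slow interval is necessarily preceded by an annihilation and followed by a creation, and $\eta$ is constant during it. With the two adjacent factors, its time integral is at most
\[|\eta|^2\int_0^\infty e^{-\sigma(1+|\eta|^2)t/N}\dd t\le N/\sigma.\]
After these integrations, there remain a factor $N^{-r}$ and $2r$ factors $O(|\eta|)$, where
\[r:=\tfrac12(p+p')-1-n_s .\]
On a fast interval, $\int_0^t|\eta+t'k|^2\dd t'\ge|k|^2t^3/12$ for every $\eta$.

It remains to use the profiles. A strand that ends with a contraction contributes $|\hat q(\zeta)\hat q'(\zeta+(\mathsf Qt)_a)|$, integrated over its initial frequency $\zeta$, for some Schwartz functions $q,q'$. A surviving strand with final frequency $\eta_a$ contributes $|\hat q(\eta_a-(\mathsf Qt)_a)|$. The tagged particle contributes $|\hat q(\eta_0+\sum_a(\mathsf Qt)_a)|$. Hence, for every $A$,
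\[|\hat{\mathcal H}_N(\eta)|\le C_A(\eta)\,N^{-r}\int_{\R_+^{n_f}}\la t\ra^{2r}e^{-c|t|^3/N}\la\mathsf Qt\ra^{-A}\,\dd t,\]
where $C_A(\eta)$ is locally bounded, and is rapidly decaying for closed histories. Hoffman's bound~\cite{Hoffman} states that $\operatorname{dist}(t,\mathcal C)\le C|\mathsf Qt|$ for all $t\in\R_+^{n_f}$. For large $A$, we deduce
\begin{equation}\label{eq:count}
|\hat{\mathcal H}_N(\eta)|\lesssim C_A(\eta)\,N^{(\dim\mathcal C-r)/3}.
\end{equation}

\step2 Proof of (i).\\
The strands start at distinct events, and each has a nonzero wave vector in its first interval. Ordering them by their starting events exhibits a triangular structure, so that $\operatorname{rank}\mathsf Q\ge p+p''$. Therefore,
\begin{equation}\label{eq:rank}
\dim\mathcal C\le n_f-p-p''=r-\tfrac12(p-p').
\end{equation}
For an open history, \eqref{eq:count} shows that $\hat{\mathcal H}_N\to0$ locally uniformly. With the $L^2$ bound~\eqref{eq:dom}, this proves~(i).

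\step3 Proof of (ii).\\
By~\eqref{eq:count}, we need to show that $\dim\mathcal C<r$ for generic $\mathbf l$.

We first check that $r=p-1-n_s\ge1$. The slow intervals cut the history into $n_s+1$ blocks, each starting with a creation and ending with an annihilation. If $n_s+1=p$, the first block would contain exactly one creation, so no background particle would remain after it. This is excluded as $p\ge2$.

Every wave vector in the history is a linear form in $\mathbf l$, with integer coefficients determined by the type. We may assume that the forms carried by annihilated and screened particles are nonzero, as the type does not occur otherwise. Let $\mathcal Y\subset\R^p$ be the dense set where none of the nonzero forms vanishes. Write $\mathbf l=(y^1,\dots,y^d)$ with $y^\nu\in\R^p$, and restrict to $y^1\in\mathcal Y$. The set of fast intervals then depends only on the type. The matrix $\mathsf Q$ is obtained by stacking $\mathsf Q(y^1),\dots,\mathsf Q(y^d)$, where $\mathsf Q(y)$ is a $(p+p'')\times n_f$ matrix that is linear in $y$. As in Step~2, $\dim\ker\mathsf Q(y)=r$ for $y\in\mathcal Y$. We distinguish two cases.

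Suppose first that $\ker\mathsf Q(y)$ is not constant on $\mathcal Y$. Then some minor of order $p+p''+1$ of the stack of $\mathsf Q(y^1)$ and $\mathsf Q(y^2)$ is a nonzero polynomial. This is where we use $d\ge2$. Outside its zero set, $\dim\ker\mathsf Q<r$, as desired.

Suppose now that the kernel is constant on $\mathcal Y$. By density, every $t\in\mathcal C$ satisfies
\begin{equation}\label{eq:all}
\mathsf Q(y)t=0\qquad\text{for all $y\in\R^p$.}
\end{equation}
We claim that $t=0$. Form a graph with one edge for each particle and each interval of its life, oriented forward in time. Join consecutive edges of the same particle, and glue both ends of each background particle to the corresponding partners. Scalar wave numbers are conserved at each vertex, and are determined by their values at the creations. Hence $y\in\R^p$ parametrizes all divergence-free flows on this graph.

Assume that $t_i>0$. As the interval $i$ is fast, some strand $a$ has an edge $e$ in this interval that carries a nonzero flow for some $y$. So $e$ lies on a cycle. Removing $e$ splits the strand into two paths $a^-$ and $a^+$, and the rest of the cycle joins $a^-$ to $a^+$. Keep the portion between its last visit to $a^-$ and its next visit to $a^+$, and close it up along the strand. The resulting cycle meets $a$ along a single segment, which contains $e$. Let $y$ be the unit flow on this cycle, directed forward along the segment. Then $(\mathsf Q(y)t)_a$ is the total duration of the segment, so it is at least $t_i$. This contradicts~\eqref{eq:all}. Thus $\dim\mathcal C=0<r$.
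\end{proof}

\subsection{Limits of correctors}
Let $\Omega:=\sum_{i=0}^j\la v_i\ra$ on $\Fc_j$.

\begin{prop}\label{prop:lim}
\begin{enumerate}[(i)]
\item For fixed $L,m,l$ and any Schwartz function $q$, as $N\uparrow\infty$,
\[\|\Omega^2g^m_j\|\to0\quad(j\ge1),\qquad N^{1/2}\Big(\|a_l(q)g_j^m\|_{-1}+\sum_{i}\|v_i\,a_l(q)g_j^m\|_{-1}\Big)\to0\quad(j\ge2).\]
\item We have
\[\lim_{L\uparrow\infty}\ \limsup_{m\uparrow\infty}\ \limsup_{N\uparrow\infty}\big\|\Oc g^m-(\gamma\Dc\nabla h,\,-\gamma v\cdot\Dc\nabla h)\big\|=0 .\]
\end{enumerate}
\end{prop}

\begin{proof}
\step1 Proof of (i).\\
We start with velocity moments. The weight $\Omega$ commutes with $\Pi_m$ and with free transport. Its iterated commutators with $\Lambda$ have order at most one and bounded coefficients. Its iterated commutators with $\Ab$, $\Ab^*$ and $N(\Vb-\Vb_0)$ are sums of operators of the same form, with other Schwartz profiles, and with $D_l$ possibly replaced by a multiplication of size $O_m(|K_l|)$. All are bounded from $\Xc$ to $\Xc^*$, uniformly in $N$. Differentiating the equation for $e^{iy\Omega}g^m$ at $y=0$, Proposition~\ref{prop:model} gives $\|\Omega^rg^m\|_\Xc\lesssim_{m,r,\sigma}1$ for all $r$. Commuting $\Omega$ with $a_l(q)$ only changes the profile, so
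\begin{equation}\label{eq:mom}
\|\Omega^rg_j^m\|+N^{1/2}\|\Omega^ra_l(q)g^m_j\|\lesssim_{L,m,r,q,\sigma}1 .
\end{equation}
By a smooth cutoff in velocity, it is thus enough to prove (i) without weights.

For $j\ge2$, Lemma~\ref{lem:hist}(i), \eqref{eq:dom} and dominated convergence show that each Taylor coefficient of $N^{1/2}a_l(q)g_j^m(\alpha)$ tends to zero in $\|\cdot\|_{-1}$. By~\eqref{eq:holo} and Lemma~\ref{lem:vitali}, so does its value at $\alpha=1$.

Now let $j\ge1$, and write $g^m_j=g'+g''$, where $g''$ is the component on which all wave vectors vanish. Since wave vectors sum to zero, each mode of $g'$ has $k_i\ne0$ for some $i\ge1$. Splitting at $|\eta_i|=N^{1/4}$ gives $\|g'\|\lesssim_{L,m}N^{-1/4}\|g^m\|_\Xc$. Next, $\sigma\Lambda g''$ equals the corresponding component of $-\Ab^*g^m_{j+1}$, with $g^m_{m+1}:=0$. Hence
\[\|g''\|\lesssim_m\varrho\sum_l|K_l|\,\|a_lg_{j+1}^m\|_{-1}\to0 .\]

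\step2 Reduction of (ii) to $m=1$.\\
Fix $m$. The Taylor coefficients of $\Oc g^m(\alpha)-\Oc g^1(\alpha)$ consist of closed histories with $p\ge2$. By Lemma~\ref{lem:hist}(ii) and~\eqref{eq:dom}, each type contributes, as $N\uparrow\infty$, at most
\[CL^{-dp}\sum_{\mathbf l\in\mathcal Z}\vartheta(l_1)\cdots\vartheta(l_p),\]
where $\mathcal Z$ is a closed Lebesgue-null set independent of $L$. These Riemann sums tend to zero as $L\uparrow\infty$. By~\eqref{eq:holo} and Lemma~\ref{lem:vitali},
\[\lim_{L\uparrow\infty}\limsup_{N\uparrow\infty}\|\Oc g^m-\Oc g^1\|=0\qquad\text{for each $m$.}\]
As~\eqref{eq:top} is uniform in $N$ and $L$, it only remains to compute the limit of $\Oc g^1$.

\step3 Computation for $m=1$.\\
Here $p=1$ and each strand lasts a single interval, so $|\mathsf Qt|\gtrsim_L|t|$. By dominated convergence, the limit of each history is obtained by dropping the damping in~\eqref{eq:R0}. For small $\alpha$, summing over the screenings then amounts to replacing $g^1(\alpha)$ by
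\[\frac\varrho N\sum_l\frac{e^{il\cdot(x_0-x_1)}}{i|l|\kappa_l}\,(K_l\cdot\gamma\nabla h)(v_0)\,y_l(v_1),\qquad y_l:=\big(Z_\alpha(\hat l\cdot v)Z_\alpha-u-i0\big)^{-1}\gamma,\qquad u:=\hat l\cdot v_0 .\]
Set $\kappa:=1+\alpha(\kappa_l-1)$, $\rho_0:=\la\gamma,y_l\ra$ and $\rho_1:=\la(\hat l\cdot v)\gamma,y_l\ra$. By~\eqref{eq:ell}, the equation for $y_l$ reads
\[(\hat l\cdot v-u-i0)y_l=\big(1-(\kappa-1)\rho_1\big)\gamma-(\kappa-1)\rho_0(\hat l\cdot v)\gamma .\]
Pairing with $\gamma$ gives $\kappa\rho_1-u\rho_0=1$. Solving for $y_l$ and pairing with $(\hat l\cdot v)\gamma$, we find
\[\rho_1=\frac{\kappa\Phi(u)}{1+(\kappa^2-1)\Phi(u)},\qquad\rho_0=\frac{(\Phi(u)-1)/u}{1+(\kappa^2-1)\Phi(u)} .\]
These expressions are bounded and holomorphic for $\alpha$ near $[0,1]$, uniformly in $u,l$. By Lemma~\ref{lem:vitali}, they also give the limit at $\alpha=1$, where
\[\operatorname{Im}\rho_0=\frac{\kappa_l^2\pi M_1(u)}{|1+w_l\Phi(u)|^2},\qquad\operatorname{Im}\rho_1=\frac{\kappa_l\pi uM_1(u)}{|1+w_l\Phi(u)|^2}.\]
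The real parts of $\rho_0$ and $\rho_1$ are odd and even in $u$, respectively, and cancel between $l$ and $-l$ in the sums below. We obtain, in $L^2$ as $N\uparrow\infty$,
\begin{align*}
\Oc'g^1&\to L^{-d}\sum_l\frac{w_l^2\rho_0}{i|l|\kappa_l^2}\,(l\otimes l)\gamma\nabla h=\gamma\Dc_L\nabla h,\\
\Oc''g^1&\to L^{-d}\sum_l\frac{iw_l^2\rho_1}{\kappa_l}\,l\cdot\gamma\nabla h=-\gamma v\cdot\Dc_L\nabla h,
\end{align*}
where $\Dc_L$ is the Riemann sum of~\eqref{eq:D} over $\frac{2\pi}L\mathbb Z^d\setminus\{0\}$. Since $\Dc_L\to\Dc$ locally uniformly, (ii) follows.
\end{proof}

\section{Proof of main results}\label{sec:proof}
Let $\iota:L^2(M)\to L^2(M^N)$ be the isometry $\iota h:=h(v_0)$. Its adjoint is the conditional expectation given $v_0$.

\subsection{Convergence of resolvents}

\begin{prop}\label{prop:res}
Let $\delta_{N,L}(\sigma):=\|R_N\iota-\iota R\|$, in operator norm. For every compact $\Sigma\subset(0,\infty)$,
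\[\lim_{L\uparrow\infty}\ \limsup_{N\uparrow\infty}\ \sup_{\sigma\in\Sigma}\delta_{N,L}(\sigma)=0 .\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:res}, the function $\sigma\mapsto R_N\iota-\iota R$ is holomorphic and bounded by $2$ on $\re\sigma>0$. By Lemma~\ref{lem:vitali}, it suffices to treat each fixed $\sigma\ge\bar\sigma$. Here it matters that $\bar\sigma$ does not depend on $L$. Let $\varphi,\psi,\Psi$ be as in Proposition~\ref{prop:apriori}. All estimates below are uniform in $\varphi$.

\step1 Corrected test functions.\\
Fix $h\in C_c^\infty(\R^d)$, and use $u=\gamma h+g^m$ in~\eqref{eq:weak}. This is allowed by~\eqref{eq:mom} and the corrector equation. Lemma~\ref{lem:hier} gives $\Lb(\gamma h)=\sigma\gamma Sh+s$, and by definition $\Mb_1g^m=-s+\Ab g^m_m-\Ab^*g_1^m$. Comparing $\Lb$ with $\Mb_1$, we get
\[\Lb u=\sigma\gamma Sh+\big(\nabla_{v_0}+\tfrac12v_0\big)\cdot\Oc'g^m+\Oc''g^m+\Ab g_m^m+r_1+r_2+r_3,\]
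where
\begin{gather*}
r_1:=\big(\sigma(\mathbb S+\Lambda)+\Kb\big)g^m,\qquad r_2:=\varrho\sum_l\kappa_l^{-1}a_{-l}^\dagger(\tilde D_l-D_l)g^m,\\
r_3:=\varrho\sum_{j=2}^m\sum_l\big(\kappa_l^{-1}(\tilde D_l-D_l)a_l+E_lb_l\big)g_j^m .
\end{gather*}
Let $N\uparrow\infty$ with $L,m$ fixed. By Proposition~\ref{prop:apriori}, the quantities $\|\psi_j\|_+$ and $[\psi_j]$ stay bounded for $j\le m+1$. The operator $\mathbb S+\Lambda$ is a multiplication of size $O(\Omega^2)$, and $\Kb$ can be moved onto $\Psi$. For $r_2$, we apply~\eqref{eq:ann} to $a_{-l}\Psi$. This yields
\[|\la\Psi,g^m\ra|+|\la\varphi,\Jc g^m\ra|+|\la\Psi,r_1\ra|+|\la\Psi,r_2\ra|\lesssim_{L,m,\sigma}\|\Omega^2g^m\|,\]
which tends to zero by Proposition~\ref{prop:lim}(i). Tame operators are bounded for $\|\cdot\|_{-1}$ by duality. The same proposition, with dominated convergence in $l$, thus gives $\|r_3\|_{-1}\to0$, whence $\la\Psi,r_3\ra\to0$.

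\step2 Removal of the truncation.\\
By Proposition~\ref{prop:apriori} and~\eqref{eq:top},
\[\limsup_{N\uparrow\infty}|\la\psi_{m+1},\Ab g_m^m\ra|\lesssim_{L,\sigma}m^{-3/2}.\]
We let $m\uparrow\infty$ at fixed $L$, and then $L\uparrow\infty$. The remaining terms only involve $\iota^*\psi$, which is bounded in $H^1(M)$ uniformly in $N,L$, by Lemma~\ref{lem:res}. Moreover,
\[\big(\nabla+\tfrac12v\big)\cdot(\gamma\Dc\nabla h)-\gamma v\cdot\Dc\nabla h=\gamma\,(\nabla-v)\cdot\Dc\nabla h.\]
Proposition~\ref{prop:lim}(ii) therefore gives
\begin{equation}\label{eq:weaklim}
\lim_{L\uparrow\infty}\ \limsup_{N\uparrow\infty}\ \sup_\varphi\big|\la\iota^*\psi,(1-\Gc)h\ra_{L^2(M)}-\la\iota^*\varphi,h\ra_{L^2(M)}\big|=0 .
\end{equation}

\step3 Conclusion.\\
Let $\mathcal E$ be the form of $1-\Gc$, which is an equivalent scalar product on $H^1(M)$. The functions $\chi:=(\iota^*R_N^*-R\iota^*)\varphi$ are bounded in $H^1(M)$, and~\eqref{eq:weaklim} says that $\mathcal E(\chi,h)\to0$ for each $h\in C_c^\infty$. Now
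\[\|\chi\|_{L^2(M)}=\sup\big\{|\mathcal E(\chi,Re)|:\|e\|_{L^2(M)}\le1\big\}.\]
The embedding $H^1(M)\subset L^2(M)$ is compact, so these functions $Re$ form a relatively compact subset of $H^1(M)$. They can be approximated to any accuracy by finitely many elements of $C_c^\infty$. Thus $\sup_\varphi\|\chi\|_{L^2(M)}$, which equals $\delta_{N,L}(\sigma)$, tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $P^N_\tau:=e^{\tau\Gc_N}$ and $P_\tau:=e^{\tau\Gc}$. As in the proof of the Trotter--Kato theorem, differentiating $P^N_{\tau-s}R_N\iota RP_s$ in $s$ gives
\[R_N(\iota P_\tau-P_\tau^N\iota)R=\int_0^\tau P^N_{\tau-s}(\iota R-R_N\iota)P_s\,\dd s .\]
Hence $\|(\iota P_\tau-P^N_\tau\iota)R^2\|\le(2+\tau)\delta_{N,L}(\sigma)$. Since $\Gc$ is self-adjoint, $\|(1-\Gc)^2P_\epsilon\|\lesssim\epsilon^{-2}$ for $0<\epsilon\le1$. For $\phi\in L^2(M)$, we deduce
\begin{equation}\label{eq:TK}
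\|P_\tau^N\iota\phi-\iota P_\tau\phi\|\le C(2+\tau)\epsilon^{-2}\delta_{N,L}(\sigma)\|\phi\|+2\|P_\epsilon\phi-\phi\| .
\end{equation}
The last term tends to zero with $\epsilon$, uniformly for bounded $\sigma$, by density of $H^1(M)$. Velocity reversal conjugates $P^N_\tau$ to its adjoint and commutes with $P_\tau$, so~\eqref{eq:TK} also holds for $(P_\tau^N)^*$.

Take $\phi:=f^\circ/M$. The initial density is $F_0^N/M^N=\phi(v_0)\,\mathsf p$, where $\mathsf p$ has mean one and is proportional to $\exp(\frac1N\sum_{j\ge1}W_L(x_0-x_j))$. For fixed $L$, the exponent is bounded. It converges in $M^\otimes$-probability to a constant by the law of large numbers, and thus also in $M^N$-probability by Lemma~\ref{lem:lift}. As $v_0$ is independent of the positions, $\|\phi(v_0)(\mathsf p-1)\|\to0$. Since $F^N_{N\tau}/M^N=(P^N_\tau)^*(F_0^N/M^N)$, estimate~\eqref{eq:TK} and Proposition~\ref{prop:res} prove~\eqref{eq:main} on every bounded interval $[0,T]$.

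Let $e(\tau)$ be the norm in~\eqref{eq:main}. Both semigroups are contractions and preserve constants, so
\begin{equation}\label{eq:long}
\sup_{\tau\ge T}e(\tau)\le e(T)+2\|P_T\phi-1\|_{L^2(M)}.
\end{equation}
By the Gaussian Poincar\'e inequality, the last norm is at most $e^{-\sigma T}\|\phi\|$. Letting $T\uparrow\infty$ proves~\eqref{eq:main}. Applying $\iota^*$ gives the statement on $f^N$.\qed

\subsection{Proof of Corollary~\ref{cor:fdd}}
For bounded functions $h_1,\dots,h_k$ and times $\tau_1\le\dots\le\tau_k$, the Markov property gives
\[\mathbb E\prod_{i=1}^kh_i(V_0(N\tau_i))=\Big\la\frac{F_0^N}{M^N},\,P^N_{\tau_1}h_1P^N_{\tau_2-\tau_1}h_2\cdots P^N_{\tau_k-\tau_{k-1}}\iota h_k\Big\ra_{L^2(M^N)}.\]
Multiplication by $h_i(v_0)$ is bounded and intertwines with $\iota$. Applying~\eqref{eq:TK} $k$ times, from right to left, we may replace each $P^N$ by $P$ in the limit.\qed

\subsection{Proof of Theorem~\ref{th:zero}}
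By Proposition~\ref{prop:res}, we can choose $\sigma_*(L)\to0$ so slowly that
\[\epsilon_L:=\limsup_{N\uparrow\infty}\ \sup_{\sigma_*(L)\le\sigma\le1}\delta_{N,L}(\sigma)\to0 .\]
Choose $N_*(L)$ strictly increasing such that this supremum is at most $\epsilon_L+1/L$ for $N\ge N_*(L)$. Set $L_*(N):=\max\{L:N_*(L)\le N\}$. Then $\delta_{N,L_N}(\sigma_N)\to0$ along all sequences in the statement. Increasing $N_*$ if needed, we also have $\|\mathsf p-1\|\to0$.

Since $\Dc$ is continuous and positive definite, the form $\int\nabla h\cdot\Dc\nabla h\,M$ is closable, and its closure vanishes only on constants. Let $P^0_\tau$ be the associated semigroup. As $\sigma\downarrow0$, the forms of $-\Gc$ decrease to this form on $H^1(M)$. Closed nonnegative forms that decrease to a closable form converge to its closure in the strong resolvent sense~\cite[Theorem~VIII.3.11]{Kato}. Hence $P_\tau\phi\to P^0_\tau\phi$, locally uniformly in $\tau$. Together with~\eqref{eq:TK}, this proves the claim on bounded time intervals. Finally, $P_T^0\phi\to1$ as $T\uparrow\infty$ by the spectral theorem, and~\eqref{eq:long}, with $P^0$ in place of $P$, gives uniformity in time.\qed

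\end{document}
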